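\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\ft}{\mathfrak t}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bt}{\boxtimes}
\newcommand{\vt}{\mathbin{\bar\otimes}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hilb}{Hilb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

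\begin{document}

\title{Fusion rules for orbifolds by compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the orbifold of a completely rational conformal net by an arbitrary
compact Lie group, we classify the irreducible representations and decompose
the fusion product of any two of them as a direct integral. The result covers
the continuous spectrum of the Virasoro net with $c=1$ and of the
$W$-algebras of type $ADE$ whose central charge equals the rank.
\end{abstract}

\section{Introduction}

This paper computes the fusion product for the orbifold of a chiral conformal
field theory by a compact Lie group $K$. When $\dim K>0$, the irreducible
representations of the orbifold come in continuous families, and the product
of two of them need not be a direct sum of irreducible ones.

In \cite{A}, Abe found all fusion rules for the free bosonic orbifold $M(1)^+$
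of rank one (see \cite{ADL} for higher rank). This vertex operator algebra is
also the orbifold of the level one $SU(2)$ theory by $O(2)$, and his table
already shows the difficulty: any two of the modules $M(1)(\theta)^\pm$ have a
nonzero intertwining operator into every $M(1,\lambda)$. The tensor category
recently constructed for $M(1)^+$ in \cite{ALY} does not contain these two
modules. Abstract tensor categories with a continuous fusion rule of this kind
are studied in \cite{MS}.

For a finite group, the picture proposed in \cite{DVVV,DPR} is now
established. The representations of the orbifold are the equivariant twisted
representations of the original theory, compatibly with fusion
\cite{Ki,X1,Mu,DRX,Mc2}, and the finiteness hypothesis needed for vertex
operator algebras has been removed in \cite{Ri}. For a group of positive
dimension, the tensor structure is understood on representations of finite
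statistical dimension \cite{DR,Mu,Mc1}, but these are in general a small part
of the whole. The simplest nonabelian connected example is the Virasoro net
with $c=1$, which is the orbifold of the level one $SU(2)$ theory by $SO(3)$.
Its representations $L(1,p^2)$ with $2p\in\Z$ fuse like those of $SU(2)$
\cite{Re}, and all the others have infinite statistical dimension
\cite{Ca,X2}. Rehren and Tuneke \cite{RT} computed the product of a
representation of the first kind with one of the second. To our knowledge, the
product of two of the second kind has not been computed. In physics, Runkel and
Watts \cite{RW} obtained couplings for these weights from a limit of minimal
models, and Gaberdiel and Suchanek \cite{GS} interpreted such limits as
continuous orbifolds.

Since the answer is a direct integral, we work with conformal nets. There the
fusion product $\bt$ (composition of endomorphisms, or Connes fusion) is
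defined for all representations. Unitary strongly rational vertex operator
algebras give completely rational nets by \cite{O}, although we do not need
this fact. Our results concern unitary representations. We do not determine the
dimensions of the spaces of algebraic intertwining operators.

Let $\A$ be a conformal net with an action of $K$. For $g\in K$, a $g$-twisted
representation of $\A$ is the counterpart of a $g$-twisted module. In a
$K$-twisted representation, the element $g$ is replaced by a spectral measure
on $K$. The group $K$ acts on twisted representations by $X\mapsto{}^kX$. If
$X$ is an irreducible $g$-twisted representation, its stabilizer $K_X$ acts
projectively on the Hilbert space of $X$ and commutes with the orbifold $\A^K$.
For an irreducible projective representation $\rho$ of $K_X$ with the same
multiplier, let $X_\rho$ be the multiplicity space of $\rho$. Our main result
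is as follows.

\begin{theorem}
Let $\A$ be a strongly additive conformal net and $K$ a compact Lie group of
automorphisms of $\A$.

\noindent
(1) The tensor category of all representations of $\A^K$ is equivalent to that
of $K$-equivariant $K$-twisted representations of $\A$.

\noindent
(2) If $\A$ is completely rational, then $(X,\rho)\mapsto X_\rho$ is a
bijection from the $K$-orbits of pairs $(X,\rho)$ onto the classes of
irreducible representations of $\A^K$.

\noindent
(3) If $\A$ is completely rational, then
\[
X_\rho\bt Y_\tau\cong\int^\oplus_{K_X\backslash K/K_Y}
\Hom_{K_X\cap kK_Yk^{-1}}\bigl(\rho\otimes{}^k\tau,\ X\bt{}^kY\bigr)\,dk,
\]
where $dk$ is the image of Haar measure. The integrand is a direct sum of
irreducible representations with the finite multiplicities given in
\eqref{main}.

\noindent
(4) If $\A$ is holomorphic, then the representations of $\A^K$ are the
$K$-equivariant Hilbert bundles over $K$, twisted by a Borel $3$-cocycle.
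\end{theorem}

Part (4) extends the twisted quantum double of \cite{DPR} to compact Lie
groups. For the Virasoro net with $c=1$ and $2p,2q\notin\Z$, part (3) gives
\begin{equation}\label{vir}
L(1,p^2)\bt L(1,q^2)\cong\int^\oplus_{R(p,q)}L(1,r^2)\,dr,
\end{equation}
where $R(p,q)$ is the set of $r>0$ such that $\cos2\pi r$ lies between
$\cos2\pi(p+q)$ and $\cos2\pi(p-q)$. This is the support of the couplings of
\cite{RW}. It cannot be read off from the algebraic fusion rule, which is $1$
for every triple of irreducible Verma modules. For $W$-algebras of higher rank,
the multiplicity space is $L^2$ of a moduli space of flat connections on the
three-holed sphere (Corollary \ref{W}).

The proof has three parts. First we extend a representation of $\A^K$ to $\A$
by charge transporters. This construction is due to Roberts \cite{Ro} and
Longo and Rehren \cite{LR}. M\"uger \cite{Mu} used its monodromy to attach a
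group element to an irreducible soliton. We show that, without any
irreducibility or finiteness assumption, the monodromy is a representation of
$C(K)$, and this gives (1). Next we show that the twisted representations of a
completely rational net are completely reducible for automorphisms of any
order. Here we use the soliton of Longo and Xu \cite{LX}. Finally we decompose
a product of induced representations in the manner of Mackey \cite{Ma}. The
corresponding decomposition for the untwisted quantum double of a compact group
is due to Koornwinder, Bais and Muller \cite{KBM}.

Subsection \ref{S2.1} collects the facts on conformal nets that we use, and
Subsection \ref{S2.2} introduces $K$-twisted representations. We prove the
equivalence of tensor categories in Subsections \ref{S3.1} and \ref{S3.2}.
Subsection \ref{S3.3} treats a single conjugacy class, and Subsection
\ref{S3.4} treats completely rational nets. The main theorem is stated in
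Subsection \ref{S4.1} and proved in Subsection \ref{S4.2}. In Subsection
\ref{S4.3} we apply it to $W$-algebras, the Virasoro net and $M(1)^+$.

\section{Preliminaries}

Subsection \ref{S2.1} lists known results. Subsection \ref{S2.2} defines the
category in which we compute. All Hilbert spaces are separable, and all
representations are unital $*$-representations.

\subsection{Conformal nets and orbifolds}\label{S2.1}

A \emph{conformal net} $\A$ assigns a von Neumann algebra $\A(I)$ on a Hilbert
space $H_0$ to each interval $I$ of $S^1$. The assignment is isotonic, local,
and covariant under a positive energy projective representation $V$ of
$\mathrm{Diff}_+(S^1)$. There is a cyclic vacuum vector, unique up to a scalar.
We write $I'$ for the interior of the complement of $I$. The following facts
are standard (see \cite{GL}, and \cite{MTW} for the last one).
\begin{itemize}
\item Each $\A(I)$ is a type III factor, and $\A(I)'=\A(I')$.
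\item $\A(I)$ is the intersection of the $\A(J)$ with $\bar I\subset J$.
\item If $\bar I\cap\bar J=\emptyset$, then $\A(I)\vee\A(J)$ is naturally
isomorphic to $\A(I)\vt\A(J)$ (the split property).
\end{itemize}
We assume throughout that $\A$ is \emph{strongly additive}. This means that
$\A(I)=\A(I_1)\vee\A(I_2)$ whenever $I_1,I_2$ are obtained from $I$ by removing
a point.

Identify $S^1\setminus\{-1\}$ with $\R$. From now on $I,J,L$ denote bounded
intervals of $\R$, and $J<I$ means $\sup J\le\inf I$. Put
$\fA=\bigcup_J\A(J)$. The algebra $\A(I')$ is generated by the $\A(J)$ with
$J<I$ or $J>I$.

An \emph{automorphism} of $\A$ is the adjoint action of a unitary that fixes
the vacuum, normalizes each local algebra and commutes with $V$. The modular
conjugation of $\A((0,\infty))$ induces an antilinear automorphism $j$ with
$j(\A(J))=\A(-J)$, and $j$ commutes with all automorphisms \cite{GL}.

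Divide $S^1$ into four consecutive arcs $I_1,\dots,I_4$, and let $\mu_\A$ be
the index of $\A(I_1)\vee\A(I_3)$ in $(\A(I_2)\vee\A(I_4))'$. The net is
\emph{completely rational} if $\mu_\A<\infty$. By \cite{KLM}, such a net has
finitely many irreducible representations, each of them has finite index, and
every representation is a direct sum of irreducible ones. Moreover
$\A\otimes\A$ is again completely rational. A completely rational net is
\emph{holomorphic} if the vacuum is its only irreducible representation.

Let $K$ be a compact Lie group that acts faithfully by automorphisms
$k(x)=U_kxU_k^*$, where $U$ is a continuous unitary representation. Put
\[
\B(I)=\A(I)^K,\qquad \fB=\fA^K,\qquad \varepsilon(x)=\int_Kk(x)\,dk .
\]
The algebras $\B(I)$ act faithfully on $H_0^K$. There they form a conformal net
$\B=\A^K$, the \emph{orbifold}, which is strongly additive \cite{X2}.

For every $J$ and every unitary representation $\sigma:K\to U(d)$, there are
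$\psi_1,\dots,\psi_d\in\A(J)$ such that
\begin{equation}\label{mult}
\psi_i^*\psi_j=\delta_{ij},\qquad \sum_i\psi_i\psi_i^*=1,\qquad
k(\psi_j)=\sum_i\psi_i\,\sigma_{ij}(k)
\end{equation}
(see \cite{DR,Mu,X2}). We call $(\psi_i)$ a \emph{multiplet of type $\sigma$}.
If $x_1,\dots,x_d\in\A(J)$ transform in the same way, then
\begin{equation}\label{span}
x_j=b\psi_j,\qquad\text{where } b=\sum_ix_i\psi_i^*\in\B(J).
\end{equation}

\subsection{Twisted representations and fusion products}\label{S2.2}

An element $x$ is \emph{$K$-finite} if $k(x)=\sum_if_i(k)x_i$ is a finite sum
with $f_i\in C(K)$. Such elements are weakly dense in each local algebra. If
$E$ is a representation of $C(K)$ that commutes with a representation $\varpi$,
we write $\int\varpi(k(x))\,dE(k)$ for $\sum_i\varpi(x_i)E(f_i)$.

\begin{dfn}\label{tw}
A \emph{$K$-twisted representation} $X=(H,\pi,E)$ consists of commuting
representations $\pi$ of $\fA$ and $E$ of $C(K)$ on a Hilbert space $H$, with
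the following property. For some $I$ there is a normal representation $\pi^I$
of $\A(I')$, commuting with $E$, such that
\begin{equation}\label{twist}
\pi(x)=
\begin{cases}
\pi^I(x)& \text{if } x\in\A(J),\ J<I,\\[2pt]
\int\pi^I(k(x))\,dE(k)& \text{if } x\in\A(J)\text{ is $K$-finite},\ J>I.
\end{cases}
\end{equation}
A \emph{morphism} is a bounded operator that intertwines $\pi$ and $E$.
\end{dfn}

\begin{lem}\label{basic}
Let $X$ be a $K$-twisted representation.

\noindent
(1) For every $I$ there is exactly one $\pi^I$ as above. It commutes with
$\pi(\A(I))$ and is intertwined by all morphisms. In particular, $\pi$ is
normal on each $\A(J)$.

\noindent
(2) If $(\psi_i)$ is a multiplet of type $\sigma$ in $\A(J)$ with $J>I$, then
$E(\sigma_{ij})=\pi^I(\psi_i)^*\pi(\psi_j)$.
\end{lem}

\begin{proof}
Suppose that $\pi^I$ exists. Choose a compactly supported diffeomorphism of
$\R$ that carries $I$ onto $I_1$. It is implemented by a unitary $v\in\fB$, and
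$\pi^{I_1}(x)=\pi(v)\pi^I(v^*xv)\pi(v)^*$ satisfies \eqref{twist} for $I_1$.
The second line of \eqref{twist} is equivalent to
$\pi^I(x)=\int\pi(k^{-1}(x))\,dE(k)$. This expresses $\pi^I$ on generators of
$\A(I')$ in terms of $\pi$ and $E$, which proves (1). Part (2) follows from
\eqref{mult}.
\end{proof}

If $E$ is evaluation at $g\in K$, we call $X$ \emph{$g$-twisted}. Then
$\pi=\pi^I\circ g$ to the right of $I$, a condition that makes sense for any
automorphism $g$. For $g=1$ we recover the usual representations of the net on
$S^1$.

We say that $X$ is \emph{localized in $I$} if $H=H_0\otimes\cK$ and
$\pi^I(x)=x\otimes1$. Since $\A(I')$ is of type III, every nonzero $X$ is
unitarily equivalent to one localized in $I$, even with $\cK=\C$. If $X$ is
localized in $I$, it is localized in every $L\supset I$. Then $E(C(K))$ and
$\pi(\A(L))$ lie in $\A(L)\vt B(\cK)$. Likewise, morphisms between
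representations localized in $I$ lie in $\A(I)\vt B(\cK,\cK')$.

\begin{lem}\label{split}
Let $\mu$ be a measure on $K$ with the same null sets as $E$. Then
$x\otimes f\mapsto\pi^I(x)E(f)$ extends to a normal representation of
$\A(I')\vt L^\infty(K,\mu)$. The same holds for $\pi$ and $\A(J)$.
\end{lem}

\begin{proof}
Localize $X$ with $\cK=\C$ in an interval $I_0$ whose closure lies in $I$. Then
$E$ takes values in $\A(I_0)$ and $\pi^I$ is the identity, so the split
property applies. For the second assertion take $I>J$.
\end{proof}

Let $X_i=(H_0\otimes\cK_i,\alpha_i,E_i)$, $i=1,2$, be localized in $I$. Their
\emph{fusion product} $X_1\bt X_2$ is the space $H_0\otimes\cK_1\otimes\cK_2$
with the representation $(\alpha_1\otimes\id)\circ\alpha_2$ of $\fA$. The
commuting representations $E_1\otimes1$ and $(\alpha_1\otimes\id)\circ E_2$
define a representation of $C(K\times K)$, and $C(K)$ acts through the
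multiplication map $K\times K\to K$. Applying \eqref{twist} twice shows that
$X_1\bt X_2$ is $K$-twisted and localized in $I$. For morphisms
$t_i:X_i\to X_i'$, put
\[
t_1\bt t_2=(\alpha_1'\otimes\id)(t_2)\,(t_1\otimes1).
\]
This makes $\bt$ an associative bifunctor, which is independent of the
localizations up to canonical unitaries. The product of a $g$-twisted and an
$h$-twisted representation is $gh$-twisted. For the net $\B$ and the trivial
group, $\bt$ is the usual fusion product of representations.

For $X=(H_0\otimes\cK,\alpha,E)$ localized in $I$ and $k\in K$, define ${}^kX$
by
\[
{}^k\alpha=\Ad U_k\circ\alpha\circ k^{-1},\qquad
{}^kE(f)=U_kE\bigl(f(k\,\cdot\,k^{-1})\bigr)U_k^* .
\]
Then ${}^k(X\bt Y)={}^kX\bt{}^kY$. If $X$ is $g$-twisted, then ${}^kX$ is
$kgk^{-1}$-twisted.

\begin{dfn}
Let $P$ be a closed subgroup of $K$. A \emph{$P$-equivariant structure} on $X$
is a continuous unitary representation $W$ of $P$ on $H$ such that
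\[
W_p\pi(x)W_p^*=\pi(p(x)),\qquad
W_pE(f)W_p^*=E\bigl(f(p^{-1}\cdot\,p)\bigr).
\]
We write $X^P$ for the space of $W$-invariant vectors.
\end{dfn}

Morphisms of equivariant representations are required to intertwine $W$. If $X$
is localized, then $W_p=c_pU_p$ with unitary morphisms $c_p:{}^pX\to X$. In
particular $W_p\pi^I(x)W_p^*=\pi^I(p(x))$. A product of two $P$-equivariant
representations is $P$-equivariant by means of $c_p\bt c'_p$. On $\fB$, both
lines of \eqref{twist} read $\pi=\pi^I$. Hence $X^P$ is a representation of the
net $\B$.

\section{Representations of the orbifold}

The first two subsections show that $X\mapsto X^K$ is an equivalence of tensor
categories. The third reduces irreducible representations of $\B$ to
$g$-twisted representations of $\A$. The fourth studies these when $\A$ is
completely rational.

\subsection{Invariant vectors}\label{S3.1}

\begin{lem}\label{ff}
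Let $X$ and $Y$ be $K$-equivariant $K$-twisted representations.

\noindent
(1) For every $J$, the set $\pi(\A(J))X^K$ spans a dense subspace of $X$.

\noindent
(2) Every morphism $t:X^K\to Y^K$ of representations of $\B$ extends uniquely
to a morphism $X\to Y$.
\end{lem}

\begin{proof}
Let $\xi_1,\dots,\xi_d$ be vectors of $X$ that transform according to $\sigma$,
and let $(\psi_i)$ be a multiplet of type $\bar\sigma$ in $\A(J)$. Then
$\eta=\sum_i\pi(\psi_i)\xi_i$ is invariant, and $\xi_i=\pi(\psi_i^*)\eta$. This
proves (1).

For $x_i\in\fA$ and $\xi_i\in X^K$ we have
\[
\Bigl\|\sum_i\pi(x_i)\xi_i\Bigr\|^2
=\sum_{i,l}\bigl\langle\pi(\varepsilon(x_l^*x_i))\xi_i,\xi_l\bigr\rangle ,
\]
and the same formula holds in $Y$. The matrix $(\varepsilon(x_l^*x_i))$ is
positive, and its action on $X^K$ commutes with $t^*t$. Hence
$\pi(x)\xi\mapsto\pi(x)t\xi$ defines an operator of norm at most $\|t\|$. It
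intertwines $\pi$ and $W$.

The same construction with $\pi^I$ and $\A(I')$ gives an operator that
intertwines $\pi^I$. The two operators agree on $\pi(\A(J))X^K$ for $J<I$, so
they are equal by (1). By Lemma \ref{basic} (2), this operator also intertwines
$E$. Uniqueness follows from (1).
\end{proof}

\subsection{The monodromy of a representation of $\B$}\label{S3.2}

A representation of $\B$ localized in $I$ with $\cK=\C$ is an endomorphism
$\beta$ of $\fB$. We regard such endomorphisms, and the morphisms between them,
as given inside $\fB\subset\fA$.

\begin{pro}\label{ext}
Every such $\beta$ extends to an endomorphism $\alpha_\beta$ of $\fA$ that
commutes with $K$. There is a unique $E$ for which $(H_0,\alpha_\beta,E)$ is a
$K$-twisted representation localized in $I$, and $U$ is a $K$-equivariant
structure on it. The assignment $\beta\mapsto\alpha_\beta$ is a strict tensor
functor.
\end{pro}

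\begin{proof}
\emph{Step 1.} Given $J$, choose $I_1>J$ and a unitary $u\in\fB$ such that
$\Ad u\circ\beta$ is localized in $I_1$. Put
\[
\alpha(x)=u^*xu\qquad(x\in\A(J)).
\]
If $u'$ is another choice, then $u'u^*$ lies in $\B(L)$ for some $L>J$, and so
it commutes with $x$. Thus $\alpha=\alpha_\beta$ is a well-defined endomorphism
of $\fA$. It extends $\beta$ and commutes with $K$. If $J<I$ we may take $u=1$,
so $\alpha$ is the identity on $\A(J)$.

Let $\beta'$ be a second endomorphism, transported to $I_1$ by $u'$. If
$t:\beta\to\beta'$ is a morphism, then $u'tu^*\in\B(I_1)$ commutes with $x$.
Hence $t$ intertwines $\alpha_\beta$ and $\alpha_{\beta'}$. The unitary
$u\beta(u')$ transports $\beta\beta'$ to $I_1$, and therefore
\begin{equation}\label{tensor}
\alpha_{\beta\beta'}(x)=\beta(u')^*\alpha_\beta(x)\beta(u')
=\alpha_\beta\alpha_{\beta'}(x).
\end{equation}

\emph{Step 2.} For a multiplet $(\psi_i)$ of type $\sigma$ located to the right
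of $I$, put
\[
\Gamma^\sigma_{ij}=\psi_i^*\alpha(\psi_j),\qquad\text{so that}\qquad
\alpha(\psi_j)=\sum_i\psi_i\Gamma^\sigma_{ij}.
\]
The matrix $\Gamma^\sigma$ is unitary by \eqref{mult}. Let $(\psi'_i)$ be a
multiplet of type $\sigma'$, also to the right of $I$, and let
$t\in\Hom_K(\sigma,\sigma')$. The element $b=\sum\psi'_it_{ij}\psi_j^*$ is
$K$-invariant and lies to the right of $I$, so $\alpha(b)=b$. Computing
$\psi_i'^*\alpha(b\psi_j)$ in two ways gives
\begin{equation}\label{nat}
t\,\Gamma^\sigma=\Gamma^{\sigma'}t .
\end{equation}
In particular, $\Gamma^\sigma$ depends neither on the multiplet nor on its
location.

We use this freedom twice. First, the multiplet and the transporter $u$ may be
chosen in an arbitrarily small enlargement of $I$. Hence
$\Gamma^\sigma_{ij}\in\A(I)$. Second, given $x\in\fA$, the multiplet may be
chosen so far to the right that it and its adjoints commute with $x$ and with
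$\alpha(x)$. Then $\psi_i^*$ and $\alpha(\psi_j)$ both commute with
$\alpha(x)$. Hence $\Gamma^\sigma_{ij}\in\alpha(\fA)'$.

It follows that $\Gamma^\sigma_{ij}$ and its adjoint commute with both factors
of $\Gamma^{\sigma'}_{lm}=\psi_l'^*\alpha(\psi'_m)$. So the entries of all the
$\Gamma^\sigma$ generate a commutative $C^*$-algebra $D$. Since
$(\psi_i\psi'_l)$ is a multiplet of type $\sigma\otimes\sigma'$, we also get
\begin{equation}\label{mon}
\Gamma^{\sigma\otimes\sigma'}_{il,jm}
=\Gamma^\sigma_{ij}\Gamma^{\sigma'}_{lm}.
\end{equation}

\emph{Step 3.} Let $\chi$ be a character of $D$. By \eqref{nat}, \eqref{mon}
and Tannaka duality, there is a unique $g\in K$ with
$\chi(\Gamma^\sigma)=\sigma(g)$ for all $\sigma$. The map $\chi\mapsto g$ is
continuous, so it defines a $*$-homomorphism $E:C(K)\to D$ with
$E(\sigma_{ij})=\Gamma^\sigma_{ij}$.

Take $\pi^I$ to be the identity. Then the second line of \eqref{twist} holds
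for multiplets and for elements of $\B(J)$. By \eqref{span} it holds for all
$K$-finite elements. Moreover
$k(\Gamma^\sigma)=\sigma(k)^{-1}\Gamma^\sigma\sigma(k)$, which shows that $U$
is an equivariant structure. By Lemma \ref{basic} (2), $E$ is determined by
$\alpha$ and is intertwined by the morphisms of Step 1. The last assertion now
follows from \eqref{tensor}.
\end{proof}

\begin{thm}\label{equiv}
The functor $X\mapsto X^K$ is an equivalence of tensor categories from the
$K$-equivariant $K$-twisted representations of $\A$ onto the representations of
$\B$.
\end{thm}

\begin{proof}
The functor is fully faithful by Lemma \ref{ff}, and it sends $\alpha_\beta$ to
$\beta$. Hence it is an equivalence, and the tensor functor of Proposition
\ref{ext} is an inverse.
\end{proof}

We call the support of the spectral measure $E$ the \emph{support} of the
representation $X^K$ of $\B$. It is a closed union of conjugacy classes.

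\subsection{Representations supported on one conjugacy class}\label{S3.3}

Let $Y=(H_Y,\pi_Y)$ be $g$-twisted. Define $\Ind Y$ on $L^2(K,H_Y)$ by
\[
(\pi(x)\xi)(a)=\pi_Y(a^{-1}(x))\xi(a),\qquad
(E(f)\xi)(a)=f(aga^{-1})\xi(a),
\]
with $K$ acting by left translation. Defining $\pi^I$ in the same way as $\pi$,
we see that $\Ind Y$ is a $K$-equivariant $K$-twisted representation. If $Y$ is
$P$-equivariant, then $P$ acts on $\Ind Y$ by the automorphisms
\[
(R_p\xi)(a)=W_p\,\xi(ap).
\]
Let $\Ind_PY$ be the subrepresentation fixed by all $R_p$. Then
$(\Ind_PY)^K=Y^P$.

\begin{pro}\label{class}
Let $C$ be the centralizer of $g$ in $K$. The functor $Y\mapsto Y^C$ is an
equivalence from the $C$-equivariant $g$-twisted representations of $\A$ onto
the representations of $\B$ supported on the conjugacy class of $g$. Every
factor representation of $\B$ is supported on a single conjugacy class.
\end{pro}

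\begin{proof}
If $f$ is a class function, then $E(f)$ lies in the center of the endomorphism
algebra of an equivariant representation. Class functions separate conjugacy
classes, so the last assertion follows from Theorem \ref{equiv}.

By the same theorem, it remains to study $Y\mapsto\Ind_CY$. By the
imprimitivity theorem \cite{Ma}, an operator $\Ind_CY\to\Ind_CY'$ that
intertwines $E$ and $K$ is given pointwise by a $C$-map $H_Y\to H_{Y'}$. It
intertwines $\pi$ exactly when this map intertwines $\pi_Y$ and $\pi_{Y'}$.
Thus the functor is fully faithful.

Now let $X=(H,\pi,E)$ be $K$-equivariant, with $E$ supported on the class of
$g$, which we identify with $K/C$. By the imprimitivity theorem, there is a
unitary representation $w$ of $C$ on a space $H_g$ such that
\[
H=\{\xi\in L^2(K,H_g)\mid \xi(ac)=w_c^{-1}\xi(a)\},
\]
with $E$ and $K$ acting as above. An operator on $H$ that commutes with $E$ is
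a field of operators on $K$, so it acts on the whole of $L^2(K,H_g)$. A Borel
section of $K\to K/C$ gives identifications
\[
L^2(K,H_g)=H\otimes L^2(C),\qquad L^\infty(K)=L^\infty(K/C)\vt L^\infty(C),
\]
under which such an operator $t$ becomes $t\otimes1$. Hence, by Lemma
\ref{split}, $\pi^I$ and the multiplication operators define a normal
representation of $\A(I')\vt L^\infty(K)$ on $L^2(K,H_g)$.

For $x\in\A(I')$, apply this representation to the function $a\mapsto a(x)$.
The resulting operator commutes with $L^\infty(K)$ and with left translations.
It is therefore a constant operator $\pi_g^I(x)$ on $H_g$, and $\pi_g^I$ is a
normal representation. The same construction with $\pi$ gives a representation
$\pi_g$ of $\fA$. For $K$-finite $x$, and hence for all $x$, the operator
$\pi(x)$ is the field $a\mapsto\pi_g(a^{-1}(x))$. The same holds for $\pi^I$.
Now \eqref{twist} says that $Y=(H_g,\pi_g)$ is $g$-twisted. Since the fields
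preserve $H$, the representation $w$ is an equivariant structure on $Y$. Thus
$X=\Ind_CY$.
\end{proof}

\subsection{Twisted representations of a completely rational net}\label{S3.4}

Put $M=\A((0,\infty))$. A $g$-twisted representation localized in
$I\subset(0,\infty)$ with $\cK=\C$ defines a normal endomorphism of $M$. The
fusion product corresponds to composition. By strong additivity, the morphisms
between two $g$-twisted representations are exactly the intertwiners of their
endomorphisms. The \emph{index} of $X$ is the index of $\pi(M)$ in
$\pi(\A((-\infty,0)))'$. Finiteness of the index is preserved by products and
subrepresentations, and it implies that $X$ is a finite direct sum of
irreducible representations \cite{L}.

The formula $\bar\pi(x)=\overline{\pi(j(x))}$ defines a representation $\bar X$
on the conjugate Hilbert space. It is $g^{-1}$-twisted, with
$\bar\pi^I(x)=\overline{\pi^{-I}(jg(x))}$. Its $M$-bimodule is conjugate to
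that of $X$. So if $X$ has finite index, then $X\bt\bar X$ contains the vacuum,
and it does so exactly once if $X$ is irreducible \cite{L}.

\begin{pro}\label{rat}
Let $\A$ be completely rational and let $g$ be any automorphism. There are only
finitely many irreducible $g$-twisted representations, and there is at least
one. They have finite index, and every $g$-twisted representation is a direct
sum of them.
\end{pro}

\begin{proof}
It suffices to find one nonzero $g$-twisted representation $X$ of finite index.
Indeed, any $g$-twisted $Y$ is then contained in $X\bt(\bar X\bt Y)$, and
$\bar X\bt Y$ is untwisted. So $Y$ is a direct sum of irreducible summands of
the products $X\bt N$, where $N$ runs over the finitely many irreducible
representations of $\A$.

We first treat the automorphism $g\otimes g^{-1}$ of $\A\otimes\A$. A branch
$r$ of the square root on an interval of $S^1$ induces, by diffeomorphism
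covariance, an isomorphism $\Phi_r$ from the algebra of that interval onto the
algebra of its image. Following \cite{LX}, put
\[
\Theta(x\otimes y)=\Phi_r(x)\Phi_{-r}(y),
\]
where $r$ is the principal branch on $S^1\setminus\{-1\}$. By the split
property this is a representation, and the same formula with a branch on $I'$
defines a normal representation $\Theta^I$. The two branches are exchanged at
$-1$, so $\Theta$ is twisted by the flip. The images of the two half-lines are
the two pairs of opposite quarter circles, so $\Theta$ has index $\mu_\A$.
Therefore
\[
\Pi={}^{g\otimes1}\Theta\bt\Theta
\]
has finite index and is $(g\otimes g^{-1})$-twisted. By the first paragraph,
the proposition holds for $g\otimes g^{-1}$.

Restricting $\Pi$ to the two tensor factors gives a nonzero $g$-twisted
representation $X_0$ and a nonzero $g^{-1}$-twisted representation $Y_0$ of
$\A$. By what we have just proved, $X_0\otimes Y_0$ is a direct sum of
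irreducible representations. Thus $\End(X_0)\vt\End(Y_0)$ is a direct sum of
type I factors, and so is each of its two tensor factors. Choose irreducible
subrepresentations $X\subset X_0$ and $Y\subset Y_0$, with endomorphisms
$\alpha$ and $\alpha'$.

Since $X\otimes Y$ is irreducible, there is a conditional expectation of finite
index from $M\vt M$ onto $\alpha(M)\vt\alpha'(M)$. The image of $M\otimes1$
commutes with $1\otimes\alpha'(M)$, so it lies in $\alpha(M)\otimes1$. We
obtain an expectation from $M$ onto $\alpha(M)$ that satisfies the same
Pimsner--Popa inequality. Hence $X$ has finite index.
\end{proof}

\section{Fusion rules}

We first prove a product formula that is valid for every strongly additive net,
and state the main theorem. The proof and the examples follow in separate
subsections.

\subsection{Main theorem}\label{S4.1}

By Proposition \ref{class}, the next formula applies to any two irreducible
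representations of $\B$.

\begin{pro}\label{mackey}
For $i=1,2$, let $X_i$ be a $P_i$-equivariant $g_i$-twisted representation. Put
$S_k=P_1\cap kP_2k^{-1}$. Then
\[
X_1^{P_1}\bt X_2^{P_2}\cong
\int^\oplus_{P_1\backslash K/P_2}\bigl(X_1\bt{}^kX_2\bigr)^{S_k}\,dk .
\]
Here $k$ runs over a Borel set of representatives, and $dk$ is the image of
Haar measure.
\end{pro}

\begin{proof}
Localize $X_i$ in $I$ with $\cK=\C$. Let $\alpha_i$ be its endomorphism and
$c^i_pU_p$ its equivariant structure. Multiplying $\xi(a)$ by $U_a$ localizes
$\Ind X_i$ on $H_0\otimes L^2(K)$. The operators become
\begin{gather*}
(\pi(x)\xi)(a)={}^a\alpha_i(x)\xi(a),\qquad
(W_k\xi)(a)=U_k\xi(k^{-1}a),\\
(R_p\xi)(a)=a(c^i_p)\,\xi(ap).
\end{gather*}
Hence $\Ind X_1\bt\Ind X_2$ is the space $L^2(K\times K,H_0)$ with
\begin{align*}
(\pi(x)\xi)(a,b)&={}^a\alpha_1\bigl({}^b\alpha_2(x)\bigr)\,\xi(a,b),\\
(W_k\xi)(a,b)&=U_k\,\xi(k^{-1}a,k^{-1}b),\\
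((R_p\bt R_q)\xi)(a,b)&={}^a\alpha_1\bigl(b(c^2_q)\bigr)\,a(c^1_p)\,\xi(ap,bq).
\end{align*}
The $K$-invariant vectors are the functions $\xi(a,b)=U_a\eta(a^{-1}b)$ with
$\eta\in L^2(K,H_0)$. An element $x\in\fB$ acts on $\eta(k)$ by
$\alpha_1({}^k\alpha_2(x))$, and $(p,q)\in P_1\times P_2$ sends $\eta$ to
\begin{equation}\label{act}
k\longmapsto\alpha_1\bigl(k(c^2_q)\bigr)\,c^1_pU_p\,\eta(p^{-1}kq).
\end{equation}

By Theorem \ref{equiv}, $X_1^{P_1}\bt X_2^{P_2}$ is isomorphic to
$(\Ind_{P_1}X_1\bt\Ind_{P_2}X_2)^K$. The projection onto $\Ind_{P_i}X_i$ is the
average of the $R_p$, and $\bt$ is normal in each morphism. So the product is
the space of those $\eta$ that are fixed by \eqref{act}.

After averaging over $P_1\times P_2$, such a function is determined on a double
coset by its value at one point $k$. This value is an arbitrary vector fixed by
the stabilizer of $k$. The stabilizer consists of the pairs $(p,k^{-1}pk)$ with
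$p\in S_k$. By \eqref{act}, it acts through the equivariant structure of
$X_1\bt{}^kX_2$. Thus restriction of $\eta$ to the set of representatives is
the required unitary.
\end{proof}

Now let $\A$ be completely rational. For an irreducible $g$-twisted
representation $X$ with $g\in K$, put $K_X=\{k\in K\mid{}^kX\cong X\}$. By
Proposition \ref{rat}, this subgroup has finite index in the centralizer of
$g$. It contains the identity component of the centralizer, because a connected
compact Lie group is divisible. Hence it is closed.

Let $\widetilde K_X$ be the group of pairs $(k,w)$, where $k\in K_X$ and $w$ is
a unitary on $H_X$ with $w\pi(x)w^*=\pi(k(x))$. It is a Polish group and a
central extension of $K_X$ by $U(1)$, so it is compact. Let $\Lambda_X$ be the
set of classes of its irreducible representations on which $U(1)$ acts by the
identity character. Then
\begin{equation}\label{SW}
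H_X=\bigoplus_{\rho\in\Lambda_X}\rho\otimes X_\rho,\qquad
X_\rho=(H_X\otimes\bar\rho)^{K_X},
\end{equation}
and each $X_\rho$ is a representation of $\B$.

Finally, let $\Hilb(K)$ be the category of representations of $C(K)$, with the
tensor product induced by the multiplication of $K$. For a Borel $3$-cocycle
$\omega:K^3\to U(1)$, let $\Hilb^\omega(K)$ be the same category with
associator given by multiplication by $\omega$.

\begin{thm}[Main Theorem]\label{MT}
Let $\A$ be a strongly additive conformal net, $K$ a compact Lie group of
automorphisms, and $\B=\A^K$.

\noindent
(1) The functor $X\mapsto X^K$ is a tensor equivalence from the $K$-equivariant
$K$-twisted representations of $\A$ onto the representations of $\B$.

\noindent
(2) Let $\A$ be completely rational. Each $X_\rho$ is nonzero and irreducible.
Every factor representation of $\B$ is a multiple of some $X_\rho$, and the
pair $(X,\rho)$ is unique up to the action of $K$.

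\noindent
(3) Let $\A$ be completely rational, let $X$ and $Y$ be irreducible and twisted
by $g$ and $h$ respectively, and put $S_k=K_X\cap kK_Yk^{-1}$. Then
\begin{equation}\label{main}
\begin{gathered}
X_\rho\bt Y_\tau\cong\int^\oplus_{K_X\backslash K/K_Y}\
\bigoplus_{N}\bigoplus_{\upsilon\in\Lambda_N}
m_k(N,\upsilon)\,N_\upsilon\ dk,\\
m_k(N,\upsilon)=\dim\Hom_{S_k\cap K_N}
\bigl(\rho\otimes{}^k\tau,\ \Hom(N,X\bt{}^kY)\otimes\upsilon\bigr)<\infty .
\end{gathered}
\end{equation}
Here $N$ runs over representatives of the finitely many $S_k$-orbits of
irreducible $gkhk^{-1}$-twisted representations.

\noindent
(4) Let $\A$ be holomorphic. There is a Borel $3$-cocycle $\omega$ such that
the tensor category of $K$-twisted representations is $\Hilb^\omega(K)$, with
$K$ acting by conjugation. Thus the representations of $\B$ are the
$K$-equivariant objects of $\Hilb^\omega(K)$.
\end{thm}

\subsection{Proof of main theorem}\label{S4.2}

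Part (1) is Theorem \ref{equiv}. We prove the other parts in three steps.

\medskip\noindent
\emph{Step 1.} We prove (2). Fix $g\in K$ with centralizer $C$, and let $Y$ be
a $C$-equivariant $g$-twisted representation. By Proposition \ref{rat},
\[
H_Y=\bigoplus_XH_X\otimes\Hom(X,Y),
\]
where $X$ runs over finitely many irreducible representations. The operator
$W_c$ carries the summand of $X$ onto that of ${}^cX$. So giving $Y$ is the
same as giving, for one $X$ in each $C$-orbit, a $K_X$-equivariant structure on
a multiple $H_X\otimes\cK$ of $X$. The representation $Y$ is recovered by
induction from the finite index subgroups $K_X$.

For $(k,w)\in\widetilde K_X$, Schur's lemma gives $W_k=w\otimes w'$. The
operators $w'$ form a continuous representation of $\widetilde K_X$ on $\cK$,
on which $U(1)$ acts by the inverse of the identity character. Conversely,
every such representation defines an equivariant structure. Since
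$\widetilde K_X$ is compact, $\cK$ is a direct sum of representations
$\bar\rho$ with $\rho\in\Lambda_X$.

Thus every $Y$ is a direct sum of irreducible objects, and these correspond
bijectively to the $C$-orbits of pairs $(X,\rho)$. The object attached to
$(X,\rho)$ has $Y^C=(H_X\otimes\bar\rho)^{K_X}=X_\rho$. Now (2) follows from
Proposition \ref{class}.

\medskip\noindent
\emph{Step 2.} We prove (3). Apply Proposition \ref{mackey} to the
$K_X$-equivariant representation $H_X\otimes\bar\rho$ and the $K_Y$-equivariant
representation $H_Y\otimes\bar\tau$. The integrand at $k$ is
\[
\bigl(H_{X\bt{}^kY}\otimes\bar\rho\otimes{}^k\bar\tau\bigr)^{S_k}.
\]
The product $X\bt{}^kY$ has finite index, so it is a finite direct sum of
irreducible $gkhk^{-1}$-twisted representations. The group $S_k$ permutes its
isotypic components. Hence the integrand equals
\[
\bigoplus_N\bigl(\Hom(N,X\bt{}^kY)\otimes H_N\otimes\bar\rho\otimes
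{}^k\bar\tau\bigr)^{S_k\cap K_N}.
\]
Each tensor factor carries a projective action of $S_k\cap K_N$, and the
multipliers cancel. Substituting \eqref{SW} for $H_N$ gives \eqref{main}.

\medskip\noindent
\emph{Step 3.} We prove (4). Let $X$ be an irreducible $g$-twisted
representation. Then $X\bt\bar X$ is a multiple of the vacuum and contains it
once. So $X$, localized in $I$ with $\cK=\C$, is an automorphism of $\fA$.

Let $\mathcal G$ be the group of pairs $(g,\theta)$ with $g\in K$, where
$\theta$ is an automorphism of $\fA$ that preserves $\A(L)$ for all
$L\supset I$, is the identity to the left of $I$, and equals $g$ to the right
of $I$. If $L_n\supset I$ increases to $\R$, then $\mathcal G$ is a closed
subgroup of $K\times\prod_n\Aut\A(L_n)$, so it is Polish. It maps onto $K$ by
Proposition \ref{rat}. A continuous homomorphism of Polish groups has a Borel
section over its image, so we obtain a Borel family $g\mapsto\theta_g$.

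The automorphism $\theta_g\theta_h\theta_{gh}^{-1}$ is untwisted, so it is
implemented by a unitary of $\A(I)$. Applying the same fact about sections to
$\Ad$, we find a Borel family of unitaries $u(g,h)\in\A(I)$ with
$\theta_g\theta_h=\Ad u(g,h)\circ\theta_{gh}$. Since $\A(I)$ is a factor, the
equation
\begin{equation}\label{omega}
\theta_g(u(h,k))\,u(g,hk)=\omega(g,h,k)\,u(g,h)\,u(gh,k)
\end{equation}
defines a scalar Borel function $\omega$, which is a $3$-cocycle.

To an object $(\cK,E)$ of $\Hilb(K)$, assign the space $H_0\otimes\cK$ with
\[
\pi(x)=\int\theta_g(x)\otimes dE(g).
\]
This is a $K$-twisted representation localized in $I$. Conversely, let
$(H,\pi,E)$ be $K$-twisted. By Lemma \ref{split} we may define
$\pi_0(x)=\int\pi(\theta_g^{-1}(x))\,dE(g)$. This representation commutes with
$E$ and equals $\pi^I$ on both sides of $I$. It is therefore untwisted, and so
it is a multiple $H_0\otimes\cK$ of the vacuum. Then $E$ acts on $\cK$, and
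$\pi$ has the form displayed above. An operator that intertwines $E$
intertwines $\pi$ if and only if it intertwines $\pi_0$. So our assignment is
an equivalence of categories.

The fusion product of the images of $E_1$ and $E_2$ is
$\int\theta_g\theta_h\otimes d(E_1\otimes E_2)$. The unitary
$\int u(g,h)\otimes d(E_1\otimes E_2)$ identifies it with the image of the
tensor product in $\Hilb(K)$. By \eqref{omega}, the associator becomes
multiplication by $\omega$ or by its inverse, according to the direction in
which it is written.

Finally, let $N$ be a $k$-twisted automorphism localized to the left of $I$,
and let $X$ be localized in $I$. Then $N\bt X={}^kX\bt N$, as one checks
separately to the left and to the right of a point between the two localization
intervals. So $K$ acts by conjugation. \qed

\subsection{$W$-algebras, the Virasoro net and $M(1)^+$}\label{S4.3}

Let $G$ be a compact, simple, simply connected group of type $ADE$ and rank
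$\ell$, with center $Z$ and maximal torus $T$. Let $Q\subset\ft$ be the root
lattice, with roots of square length $2$. Normalize the exponential map
$e:\ft\to T$ to have kernel $Q$.

Let $\A$ be the level one loop group net of $G$. It coincides with the lattice
net of $Q$ and is completely rational \cite{DX,Bi}. The subnet $\A^T$ is the
free bosonic net. We write $F_\lambda$ for its Fock representation of charge
$\lambda\in\ft$, which has lowest weight $(\lambda,\lambda)/2$. The irreducible
representations of $\A$ are the sums $\bigoplus_{\nu\in\lambda+Q}F_\nu$ with
$e(\lambda)\in Z$ \cite{DX}.

For $u\in G$, choose a smooth path $\gamma:\R\to G$ that equals $1$ to the left
of $I$ and $u$ to the right of $I$. Let it act on $\A(J)$ as any loop that
agrees with $\gamma$ on $J$. This defines an automorphism $X_u$ of $\fA$,
twisted by the image of $u$ in $G/Z$. Two choices of $\gamma$ differ by a loop,
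so the class of $X_u$ depends only on $u$. We have
\[
X_u\bt X_v\cong X_{uv},\qquad {}^kX_u\cong X_{kuk^{-1}} .
\]
A path in $T$ shifts the charge. With the appropriate sign convention for the
charge, this gives
\begin{equation}\label{fock}
X_{e(\lambda)}\big|_{\A^T}\cong\bigoplus_{\nu\in\lambda+Q}F_\nu .
\end{equation}
Thus the $X_u$ with $u\in Z$ are the irreducible representations of $\A$. Since
every $X_u$ is invertible, the $X_u$ with $u\in G$ are pairwise inequivalent
and exhaust the irreducible representations twisted by elements of $G/Z$.

Take $K=G/Z$. Then $\B$ is the net of the Casimir $W$-algebra of $G$ with
central charge $\ell$. Call $\lambda\in\ft$ \emph{generic} if
$(\alpha,\lambda)\notin\Z$ for all roots $\alpha$. Write $C_\lambda$ for the
conjugacy class of $e(\lambda)$, and let $\ft_+$ be a Weyl chamber. For generic
$\nu$, put
\[
\cM(\lambda,\mu,\nu)=\{(a,b)\in C_\lambda\times C_\mu\mid ab=e(\nu)\}/T .
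\]
This is the moduli space of flat $G$-connections on the three-holed sphere with
the given boundary holonomies.

\begin{cor}\label{W}
For generic $\lambda\in\ft_+$, the restrictions of the $F_\lambda$ to $\B$ are
irreducible and pairwise inequivalent. For generic $\lambda$ and $\mu$, their
fusion product over $\B$ is
\[
F_\lambda\bt F_\mu\cong\int^\oplus_{\ft_+}
L^2\bigl(\cM(\lambda,\mu,\nu)\bigr)\otimes F_\nu\ d\nu ,
\]
where $d\nu$ is Lebesgue measure. For almost all $\nu$ with
$e(\nu)\in C_\lambda C_\mu$, the multiplicity is $1$ if $\ell=1$ and infinite
if $\ell\ge2$.
\end{cor}

\begin{proof}
Put $u=e(\lambda)$ and $v=e(\mu)$. Their centralizers in $G$ equal $T$, so
$K_{X_u}=K_{X_v}=T/Z$. A path in $T$ commutes with $T$, so \eqref{fock} is the
decomposition \eqref{SW}. The normalizer of $T$ permutes the $F_\nu$ through
the Weyl group. The first assertion now follows from Theorem \ref{MT} (2).

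If $t\in T\setminus Z$ lies in $kTk^{-1}$, then $k\in C_G(t)N_G(T)$. Only
finitely many subgroups $C_G(t)$ occur, and each has smaller dimension than
$G$. So $S_k$ is trivial for almost all $k$, and Theorem \ref{MT} (3) gives
\[
F_\lambda\bt F_\mu\cong\int^\oplus_{T\backslash G/T}
X_{ukvk^{-1}}\big|_\B\ dk .
\]

Identify $T\backslash G/T$ with $(C_\lambda\times C_\mu)/G$. The cokernel of
the differential of the product map $C_\lambda\times C_\mu\to G$ at $(a,b)$ is
isomorphic to the Lie algebra of the common centralizer of $a$ and $b$. Hence
this map is a submersion almost everywhere. By Sard's theorem, the image of the
invariant measure is equivalent to Haar measure on $C_\lambda C_\mu$. For a
regular value $e(\nu)$ in the image, with $\nu$ generic, the fiber modulo $T$
is $\cM(\lambda,\mu,\nu)$. It is an orbifold of dimension $\dim G-3\ell$, and
the conditional measure on it is smooth and positive.

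Disintegrate over the fundamental alcove and insert \eqref{fock}. Every generic
point of $\ft_+$ is Weyl conjugate to $\nu_0+\nu_1$ for a unique $\nu_0$ in the
alcove and a unique $\nu_1\in Q$. This gives the stated formula.

If $\ell\ge2$, then $\dim G-3\ell>0$, so the multiplicity is infinite. Let
$G=SU(2)$, and write $\lambda=p\alpha$ and $\mu=q\alpha$ for the positive root
$\alpha$. The space $T\backslash G/T$ is parametrized by the angle
$\varphi\in[0,\pi]$ between the axes of $u$ and $kvk^{-1}$, and
\begin{equation}\label{trace}
\tfrac12\operatorname{tr}(ukvk^{-1})
=\cos2\pi p\,\cos2\pi q-\sin2\pi p\,\sin2\pi q\,\cos\varphi .
\end{equation}
This is strictly monotone in $\varphi$, so each nonempty $\cM$ is a point.
\end{proof}

For $G=SU(n)$, the spectrum of the product is therefore described by the
multiplicative Horn inequalities of \cite{AW}. For $G=SU(2)$, the net $\B$ is
the Virasoro net with $c=1$ \cite{Re}, and $F_{p\alpha}=L(1,p^2)$ when
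$2p\notin\Z$. Corollary \ref{W} and \eqref{trace} then prove \eqref{vir}. The
remaining irreducible representations come from $u=\pm1$. They are the
$L(1,p^2)$ with $2p\in\Z$, whose products are given in \cite{Re,RT}. So
\eqref{vir} completes the fusion table of this net.

We return finally to the free bosonic orbifold. Keep $G=SU(2)$ and take
$K=N_G(T)/Z\cong O(2)$, so that $\B$ is the net of $M(1)^+$. All elements $u$
of $N_G(T)\setminus T$ are conjugate under $K$, and $K_{X_u}$ has order $2$.
Thus $X_u$ splits into two irreducible representations $X_+$ and $X_-$ of $\B$.
Since $u$ is conjugate in $G$ to $e(\alpha/4)$, they are the sums of the
$L(1,(n+\frac14)^2)$ over even and over odd $n$ respectively. These are the
decompositions of $M(1)(\theta)^\pm$ found in \cite{A}.

The double cosets of $K_{X_u}$ correspond to the sets $\{k,k^{-1}\}$ with
$k\in T/Z$, and $S_k$ is trivial for almost all $k$. Moreover
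$ukuk^{-1}=-k^{-2}$, and $k\mapsto-k^{-2}$ is a bijection from $T/Z$ onto $T$.
Theorem \ref{MT} (3) and \eqref{fock} give, for all four choices of signs,
\[
X_\pm\bt X_{\pm'}\cong\int^\oplus_{(0,1/2)}\bigoplus_{n\in\Z}
F_{(r+n)\alpha}\,dr\cong\int^\oplus_{(0,\infty)}M(1,\lambda)\,d\lambda ,
\]
where $M(1,\lambda)=F_{\lambda\alpha/\sqrt2}$ in the notation of \cite{A}. The
multiplicity one agrees with Abe's fusion rules. His intertwining operators
into $M(1)^\pm$ belong to the endpoint $\lambda=0$, which has measure zero.

\end{document}
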